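\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\mc{\mathcal}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Polynomial patterns in sets of large Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_k$ be real polynomials that vanish at the origin to distinct orders. We prove that every Borel set $E\subset\R$ of Hausdorff dimension close enough to one contains points $x,x+P_1(t),\dots,x+P_k(t)$ with $t>0$. We assume neither Fourier decay nor large Hausdorff content, and the polynomials are not rescaled. For the patterns $x,x+t,x+P(t)$ of Fraser, Guo and Pramanik we obtain a dichotomy: large dimension suffices if $P'(0)\in\{0,1\}$, and otherwise some Salem set of dimension one avoids the pattern. We also show that the dimension threshold for $x,x+t,x+t^2$ is at least $2/3$, which disproves a conjecture of Zhu.
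\end{abstract}

\maketitle

\section{\bf Statement of results}

Let $P_1,\dots,P_k$ be non-zero real polynomials without constant terms. As in \cite{KO}, we call them \emph{relatively curved} if they vanish at the origin to distinct orders, so that after relabelling
\[
P_j(t)=a_jt^{d_j}+O(t^{d_j+1}),\qquad a_j\neq0,\qquad 1\le d_1<\dots<d_k .
\]
Our main result is

\begin{thm}\label{main}
Let $P_1,\dots,P_k$ be relatively curved. There is $\epsilon>0$, depending only on these polynomials, such that every Borel set $E\subset\R$ with $\dim_{\mc H}(E)>1-\epsilon$ contains configurations
\[
x,\ x+P_1(t),\ \dots,\ x+P_k(t)
\]
with $t>0$ arbitrarily small.
\end{thm}

Fraser, Guo and Pramanik \cite{FGP} considered $x,x+t,x+P(t)$, where $P(0)=0$ and $\deg P\ge2$. They found this pattern in every closed subset of $[0,1]$ that carries a probability measure with
\[
(A)\ \ \mu([x,x+\rho])\le C_1\rho^{\alpha},\qquad (B)\ \ |\hat\mu(n)|\le C_2(1-\alpha)^{-B}|n|^{-\beta/2}.
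\]
Here $\beta$ must be close to one in terms of $P$, and $\alpha$ must be close to one in terms of $P,\beta,C_1,C_2,B$. These hypotheses go back to \L aba and Pramanik \cite{LP}. Because $\alpha$ is tied to the constants, they are not conditions on dimension. The next theorem says exactly when a condition on dimension can replace them.

\begin{thm}\label{dich}
Let $P_1,P_2$ be distinct non-zero polynomials without constant terms.

(i) If $P_1$, $P_2$ and $P_1-P_2$ do not all vanish to the same order at $0$, then the conclusion of Theorem \ref{main} holds for $P_1,P_2$.

(ii) Otherwise there are $t_0>0$ and a compact set $E$ of Hausdorff and Fourier dimension one that contains no triple $x,x+P_1(t),x+P_2(t)$ with $0<|t|\le t_0$. If $P_1(t)=t$, then $E$ can be taken to contain no such triple with $t\ne0$.
\end{thm}

For the pattern of \cite{FGP}, case (i) is the case $P'(0)\in\{0,1\}$. Part (ii) also shows that, for every $k$, relative curvature is necessary in Theorem \ref{main} among families whose lowest-order terms are pairwise different.

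Let $s_*$ be the infimum of all $s$ such that every Borel set of dimension greater than $s$ contains $x,x+t,x+t^2$ for some $t\ne0$. An example of M\'ath\'e \cite{Mat} gives $s_*\ge1/2$, and Zhu \cite{Zhu} conjectured that $s_*=1/2$. Theorem \ref{main} gives $s_*<1$. The conjectured value, however, is false.

\begin{thm}\label{two3}
For every $s<2/3$ there is a compact set $E\subset[0,1]$ with $\dim_{\mc H}(E)>s$ such that $E-E$ does not contain both $t$ and $t^2$ for any $t\ne0$. In particular $s_*\ge 2/3$.
\end{thm}

We do not determine $s_*$, and the $\epsilon$ that our proof yields is very small. For $k\ge3$ we also do not classify the families in which two polynomials share their lowest-order term.\\

Let us review the earlier work on removing $(B)$. For linear patterns, dimension one is not enough (Keleti \cite{Kel}), even for Salem sets in the case of three-term progressions (Shmerkin \cite{Shm}). Kuca, Orponen and Sahlsten \cite{KOS} showed that large dimension does suffice for a two-point parabolic pattern in the plane, which is invariant under anisotropic dilations. On the line there is no such invariance. Zhu \cite{Zhu} adapted their method to find $x,x+t,x+at^2+qt$ with $|q|<1$, but in a range of $a$ that depends on $E$. Choudhary, Liang and Shen \cite{CLS} treated a large class of curves $\gamma$, replacing $\gamma(t)$ by a dilate $\lambda^{-1}\gamma(\lambda t)$ that depends on $E$.

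For a fixed pattern, both of these papers assume that the Hausdorff content of $E$ is large. So do Krause and de Orellana \cite{KO}, who treat relatively curved families that consist of monomials or have $k\le3$. (The preprint \cite{Kra} states a three-point result for all $P$ without this assumption. Theorem \ref{dich}(ii) shows that some such assumption is needed there.) Hong \cite{Hon} proved a result under a dimension hypothesis on the torus, where the pattern may wrap around. To our knowledge Theorem \ref{main} is new already for $x,x+t,x+t^2$.\\

The proof of Theorem \ref{main} has two ingredients. For $0<r\le1/2$, an interval $J\subset[1,2]$ and functions on $\T=\R/\Z$, put
\[
\rho_j=r^{d_j},\qquad T_{r,J}(f_1,\dots,f_k)(x)=\int_J\prod_{j=1}^kf_j(x+P_j(r\tau))\,d\tau .
\]
The first ingredient is a Sobolev improving estimate that is uniform in $r$.

\begin{prop}\label{sob}
Let $P_1,\dots,P_k$ be relatively curved. There is $\sigma\in(0,1]$ such that
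\[
\|T_{r,J}(f_1,\dots,f_k)\|_{L^1(\T)}\lesssim\lambda^{-\sigma}
\]
for all $r$, $J$ and $\lambda\ge1$, whenever $|f_1|,\dots,|f_k|\le1$ and, for some $j$, $\hat f_j(\xi)=0$ for $|\xi|<\lambda/\rho_j$.
\end{prop}

Estimates of this kind are due to Li \cite{Li} for $k=2$, to Hu and Lie \cite{HL} for $k=3$, and to Becker and Krause \cite{BK} for monomials. The general case appears as a hypothesis in \cite{KO}. The second ingredient is a polynomial bound for dense sets.

\begin{thm}\label{dense}
Let $P_1,\dots,P_k$ be relatively curved. There are $c_0,C_0>0$ with the following property. If $f:\T\to[0,1]$ is measurable and $\int f=\alpha\in(0,1/2]$, then for some $r\in[\alpha^{C_0},\alpha]$,
\[
\frac1r\int_r^{2r}\int_\T f(x)\prod_{j=1}^kf(x+P_j(t))\,dx\,dt\ \ge\ c_0\,\alpha^{k+1}.
\]
\end{thm}

Bourgain's energy pigeonholing \cite{Bou}, as used in \cite{DGR,FGP,KO}, gives a lower bound on $r$ that is at best exponentially small in a power of $1/\alpha$. The polynomial bound is what allows us to apply Theorem \ref{dense} to a mollified Frostman measure. To obtain it, we use entropy to find one $r$ for which $f$ is typically almost uniform at all the scales $\rho_1,\dots,\rho_k$ at once.\\

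{\bf Organisation of paper.} Section \ref{s2} reduces Proposition \ref{sob} to a sublevel set estimate, following a strategy of Christ \cite{Chr} and Christ, Durcik and Roos \cite{CDR}, and to an estimate at a single scale. These are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} proves Theorem \ref{dense}. It borrows the use of entropy to select scales from Hochman and Shmerkin \cite{HS}, and from \cite{KOS} the observation that a Frostman bound with constant one forces near-uniformity. Theorem \ref{main} follows in Section \ref{s6}. Sections \ref{s7} and \ref{s8} contain the constructions.\\

{\bf Notation.} We put $e(x)=e^{2\pi ix}$, $P_0=0$ and $\gamma_j(\tau)=a_j\tau^{d_j}$. Functions on $\T$ are identified with periodic functions on $\R$, and $f$ is \emph{$1$-bounded} if it is measurable and $|f|\le1$. For a kernel $\psi$ we write $\psi_\rho=\rho^{-1}\psi(\cdot/\rho)$. The distance from $x$ to $\Z$ is $\|x\|$, and $\E$ denotes an average. Unless we say otherwise, the constants $c$, $C$ and those implicit in $\lesssim$ and $O(\cdot)$ depend only on the polynomials.

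\section{\bf Sobolev improving estimate: Proof of Proposition \ref{sob}}\label{s2}

We use two lemmas, whose proofs are postponed.

\begin{lem}\label{sub}
There is $c>0$ with the following property. Given Borel functions $\xi_j:\R^j\to\R$, $1\le j\le k$, put
\[
X_j(u,\tau)=\xi_j\big(u_1,\dots,u_{j-1},u_j+\gamma_j(\tau)\big).
\]
Then for every $\varepsilon>0$ the set
\[
\Omega=\Big\{(u,\tau)\in[0,1]^k\times[1,2]:\ |X|\ge1,\ \Big|\sum_jX_j\gamma_j'(\tau)\Big|\le\varepsilon\Big\}
\]
has measure $O(\varepsilon^c)$, uniformly in $\xi_1,\dots,\xi_k$.
\end{lem}

\begin{lem}\label{single}
Let $P_1,\dots,P_k$ be linearly independent polynomials without constant terms. There is $\sigma_0\in(0,1]$ such that
\[
\Big|\int_I\int_\T\prod_{j=0}^kf_j(x+P_j(t))\,dx\,dt\Big|\lesssim\lambda^{-\sigma_0}
\]
for every interval $I\subset[0,1]$, every $\lambda\ge1$, and all $1$-bounded $f_0,\dots,f_k$, one of which satisfies $\hat f_j(\xi)=0$ for $|\xi|<\lambda$.
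\end{lem}

Write $T=T_{r,J}$. Fix a real even Schwartz function $\phi$ with $\hat\phi=1$ on $[-1/2,1/2]$ and $\hat\phi=0$ outside $(-1,1)$. For a function in the $j$-th slot put $S_\lambda f_j=f_j*\phi_{\rho_j/\lambda}$. Telescoping gives, in $L^1$,
\begin{multline}\label{tele}
T(f_1,\dots,f_k)=T(S_{\lambda_0}f_1,\dots,S_{\lambda_0}f_k)\\
+\sum_{\lambda=\lambda_0,2\lambda_0,4\lambda_0,\dots}\ \sum_{i=1}^kT\big(S_{2\lambda}f_1,\dots,S_{2\lambda}f_{i-1},(S_{2\lambda}-S_\lambda)f_i,S_\lambda f_{i+1},\dots,S_\lambda f_k\big).
\end{multline}
Each tuple $g=(g_1,\dots,g_k)$ in the double sum is \emph{$\lambda$-localised}: every $\hat g_j$ is supported in $\rho_j|\xi|\le2\lambda$, and one of them vanishes for $\rho_j|\xi|<\lambda/2$. If $\lambda_0$ is the parameter in Proposition \ref{sob}, then the first term of \eqref{tele} is zero. So it suffices to prove $\|T(g)\|_1\lesssim\lambda^{-\sigma}$ for $1$-bounded $\lambda$-localised tuples and large $\lambda$.

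Lemma \ref{single} and duality give $\|T(g)\|_1\lesssim r^{-1}\lambda^{-\sigma_0}$. We may therefore assume that $r\le\lambda^{-\sigma_0/2}$.

We argue by induction on $k$. The polynomials $P_j-P_k$, $j<k$, are relatively curved with orders $d_1,\dots,d_{k-1}$. Let $\sigma'$ be their exponent in Proposition \ref{sob}, with $\sigma'=1$ if $k=1$. Put $M=\lambda^\theta$ and $N=M^{6/\sigma'}$, where $\theta>0$ is so small that
\[
M^2N\le\lambda^{\sigma_0/2}\le\min(\lambda^{1/2},r^{-1}).
\]

\emph{Step 1: removing one function.} Cut $J$ into $O(M^2)$ pieces of length at most $M^{-2}$. On each piece let $c_j$ be the value of $\gamma_j'$ at the left endpoint. Write $x_j=x+P_j(r\tau)$. Since $\rho_j^{-1}P_j(r\tau)=\gamma_j(\tau)+O(r)$ in $C^1$, for $0\le s\le M/\lambda$ we have
\[
P_j(r(\tau+s))=P_j(r\tau)+\rho_jc_js+O\big(\rho_j/(M\lambda)\big).
\]
By Bernstein's inequality, $g_j$ has Lipschitz constant $O(\lambda/\rho_j)$. Shifting $\tau$ by $s$ and averaging over $s\in[0,M/\lambda]$, we get
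\[
T(g)(x)=\int_J\E_s\prod_jg_j(x_j+\rho_jc_js)\,d\tau+O(M^{-1}).
\]
By Cauchy--Schwarz,
\begin{equation}\label{cs}
\|T(g)\|_1^2\lesssim M^{-2}+\E_{s,s'}\int_J\int_\T\prod_{j=1}^kF_j(x_j)\,dx\,d\tau,
\end{equation}
where $F_j(y)=g_j(y+\rho_jc_js)\overline{g_j(y+\rho_jc_js')}$. On each piece of $J$ the functions $F_j$ do not depend on $\tau$.

\emph{Step 2: local averages.} Let $\psi=\chi^2$, where $\chi$ is a real even Schwartz function with $\int\chi^2=1$ and $\hat\chi$ supported in $[-1,1]$. We claim that each $F_j$ in \eqref{cs} can be replaced by $F_j*\psi_{\rho_j/N}$ at a cost $O(M^{-1})$.

For $j<k$, let $D=F_j-F_j*\psi_{\rho_j/N}$. Then $D*\phi_{\rho_j/\sqrt N}=O(N^{-1/2})$ uniformly, and the rest of $D$ is bounded and has no frequencies below $\sqrt N/(2\rho_j)$. Take $x_k$ as the variable of integration and apply the induction hypothesis on each piece of $J$. The total cost is $O(M^2N^{-\sigma'/2})=O(M^{-1})$.

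The first $k-1$ factors now have Lipschitz constant $O(N/\rho_{k-1})$. So replacing $F_k$ costs $O(\rho_k/\rho_{k-1})=O(r)$, and it costs nothing if $k=1$. This proves the claim.

\emph{Step 3: local frequencies.} For $y\in\R$ define
\[
g_{j,y}(v)=N^{1/2}\chi(Nv)g_j(y+\rho_jv),\qquad d\nu_{j,y}(\xi)=|\hat g_{j,y}(\xi)|^2\,d\xi .
\]
The measure $\nu_{j,y}$ has mass at most one and is supported in $|\xi|\le3\lambda$. For one index $j$ it is supported in $|\xi|\ge\lambda/4$. Translating the window $N^{1/2}\chi(N\cdot)$ by $h$ changes it by $O(N|h|)$ in $L^2$. With Plancherel's theorem this gives the total variation bound
\begin{equation}\label{tv}
\|\nu_{j,y}-\nu_{j,y'}\|_{TV}\lesssim N|y-y'|/\rho_j,
\end{equation}
and also
\[
F_j*\psi_{\rho_j/N}(y)=\int e\big(\xi c_j(s-s')\big)\,d\nu_{j,y}(\xi)+O(NM/\lambda).
\]
Insert this in \eqref{cs}. The average over $s,s'$ produces $|\E_se(s\sum_j\xi_jc_j)|^2$, which is $O(M^{-1})$ unless $|\sum_j\xi_jc_j|\le\lambda M^{-1/2}$. Since $c_j=\gamma_j'(\tau)+O(M^{-2})$, we obtain
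\begin{equation}\label{red}
\|T(g)\|_1^2\lesssim M^{-1}+\int_1^2\int_\T(\nu_{1,x_1}\otimes\dots\otimes\nu_{k,x_k})(Z_\tau)\,dx\,d\tau,
\end{equation}
where $Z_\tau=\{\xi\in\R^k:\ |\xi|\ge\lambda/4,\ |\sum_j\xi_j\gamma_j'(\tau)|\le C\lambda M^{-1/2}\}$.

Replace $x$ by $x+\sum_i\rho_iu_i$ and average over $u\in[0,1]^k$. Then $x_j$ becomes
\[
x+\sum_{i<j}\rho_iu_i+\rho_j(u_j+\gamma_j(\tau))+O(r\rho_j).
\]
By \eqref{tv}, dropping the last term costs $O(Nr)=O(M^{-1})$. Add mass at the origin to make each $\nu_{j,y}$ a probability measure, and write it as the law of its quantile function $\omega_j\mapsto q_j(y,\omega_j)$, $\omega_j\in(0,1)$. For fixed $x$ and $\omega$, apply Lemma \ref{sub} to
\[
\xi_j(v_1,\dots,v_j)=4\lambda^{-1}q_j\Big(x+\sum_{i\le j}\rho_iv_i,\ \omega_j\Big).
\]
It shows that the right side of \eqref{red} is $O(M^{-1}+M^{-c/2})$. Since $M=\lambda^\theta$, Proposition \ref{sob} follows.

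\section{\bf Sublevel set estimate: Proof of Lemma \ref{sub}}\label{s3}

We may assume that $\varepsilon$ is small. For $k=1$ the set $\Omega$ is then empty. Let $k\ge2$, assume the lemma for $\gamma_2,\dots,\gamma_k$ with exponent $c'$, and put $\delta=|\Omega|$.

We first replace $X_2,\dots,X_k$ by functions of $u_1$ alone. By Cauchy--Schwarz, the set of $(u,u',\tau)$ with $u'_1=u_1$ and $(u,\tau),(u',\tau)\in\Omega$ has measure at least $\delta^2$. Write $X'=X(u',\tau)$. On this set $X_1=X_1'$, so
\[
\Big|\sum_{j\ge2}(X_j-X'_j)\gamma_j'(\tau)\Big|\le2\varepsilon .
\]
For fixed $u_1$ and $u'-u$, the functions $\varepsilon^{-1/2}(X_j-X_j')$, $j\ge2$, have the form required by the induction hypothesis. Hence $|X-X'|\le\varepsilon^{1/2}$ on this set, apart from a subset of measure $O(\varepsilon^{c'/2})$. We may assume that this measure is at most $\delta^2/2$, since otherwise we are done.

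It follows that there is $\Omega_1\subset\Omega$ with $|\Omega_1|\ge\delta^2/4$ such that, for each $(u,\tau)\in\Omega_1$, the set of $(u_2',\dots,u_k')$ with $|X-X'|\le\varepsilon^{1/2}$ has measure at least $\delta^2/4$. For such $(u,\tau)$ and each $j\ge2$, a translation in the last coordinate shows that
\[
\big|\{w\in[-C,C]^{j-1}:\ |X_j(u,\tau)-\xi_j(u_1,w)|\le\varepsilon^{1/2}\}\big|\ge\delta^2/4 .
\]
By Fubini's theorem we can fix $w_2,\dots,w_k$ so that $|X_j-\xi_j(u_1,w_j)|\le\varepsilon^{1/2}$ for all $j\ge2$ on a subset of $\Omega_1$ of measure $\gtrsim\delta^{2k}$.

Assume that $a_1>0$; the other case is symmetric. Write $v=u_1$ and $y=v+\gamma_1(\tau)$. Then $\gamma_j'/\gamma_1'$ is a non-zero constant times $(y-v)^{\theta_j}$, where the exponents $\theta_j=(d_j-d_1)/d_1$ are positive and distinct. We obtain a function $b(v)\in\R^{k-1}$ and a set
\[
\Omega_2\subset\{(v,y):\ 0\le v\le1,\ a_1\le y-v\le2^{d_1}a_1\},\qquad|\Omega_2|\gtrsim\delta^{2k},
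\]
on which
\begin{equation}\label{sw}
\Big|\xi_1(y)+\sum_{j\ge2}b_j(v)(y-v)^{\theta_j}\Big|\lesssim\varepsilon^{1/2},\qquad|b(v)|\gtrsim1 .
\end{equation}
The second inequality holds because $|X|\ge1$ and $|X_1|\lesssim\varepsilon+\max_{j\ge2}|X_j|$ on $\Omega$.

Let $n=k(k-1)$, and let $U$ be the convex open set of points $(v^1,\dots,v^k,y^1,\dots,y^n)$ with $\max_iv^i<\min_ly^l$. At each point of $U$ consider the linear map
\[
A:(b^1,\dots,b^k)\mapsto\big(p_i(y^l)-p_1(y^l)\big)_{i\le k,\,l\le n},\qquad p_i(y)=\sum_{j\ge2}b^i_j(y-v^i)^{\theta_j}.
\]
We claim that the real analytic function $\det A^*A$ is not identically zero on $U$. Fix $v^1<\dots<v^k$, and suppose that $p_1=\dots=p_k$ on $(v^k,\infty)$. By analytic continuation $p_1=p_i$ on $(v^i,\infty)$, so $p_1$ vanishes at $v^2,\dots,v^k$. A non-trivial combination of $k-1$ distinct powers has at most $k-2$ positive zeros. Thus $p_1=0$, and every $b^i$ is zero. As the domain of $A$ has dimension $n$, some choice of $y^1,\dots,y^n$ makes $A$ injective. This proves the claim.

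By two applications of H\"older's inequality, the set of points with $(v^i,y^l)\in\Omega_2$ for all $i,l$ has measure $\gtrsim|\Omega_2|^{kn}$. It lies in a fixed compact subset of $U$. At each of its points, \eqref{sw} shows that $A$ maps the vector $(b(v^i))_i$, of length $\gtrsim1$, to a vector of length $O(\varepsilon^{1/2})$. Hence $\det A^*A\lesssim\varepsilon$ there. On a compact set, the $\varepsilon$-sublevel set of a non-zero real analytic function has measure $O(\varepsilon^c)$ for some $c>0$. Therefore $\delta^{2k^2n}\lesssim\varepsilon^c$, and the lemma is proved.

\section{\bf The estimate at a single scale: Proof of Lemma \ref{single}}\label{s4}

This is a real-variable form of a theorem of Peluse \cite{Pel}; for polynomials of distinct degrees see \cite{KMPW}. We follow the usual route of PET induction \cite{Ber} and degree lowering \cite{Pel,PP}. In this section $0<\delta\le1/2$, and $C$ may change from line to line.

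Put $\Delta_hf(x)=f(x+h)\overline{f(x)}$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_n}$ for $h\in\T^n$. The Gowers norms are defined by $\|f\|_{U^n}^{2^n}=\iint\Delta_hf\,dx\,dh$. They satisfy $\|f\|_{U^{n+m}}^{2^{n+m}}=\int_{\T^n}\|\Delta_hf\|_{U^m}^{2^m}dh$, and $\|f\|_{U^2}^4\le\max|\hat f|^2$ when $f$ is $1$-bounded. If $b_i$ is $1$-bounded and independent of $h_i$, then $n$ applications of Cauchy--Schwarz give
\begin{equation}\label{box}
\Big|\int_{\T^n}W\prod_{i=1}^nb_i\,dh\Big|^{2^n}\le\iint\prod_{\omega\in\{0,1\}^n}\mc C^{|\omega|}W(h^\omega)\,dh^0dh^1 .
\end{equation}
Here $\mc C$ is complex conjugation and $h^\omega=(h_1^{\omega_1},\dots,h_n^{\omega_n})$. Let $\Lambda$ denote the integral in Lemma \ref{single}.

\begin{lem}\label{pet}
For each $m$ there is $s\ge2$ such that, for $1$-bounded functions, $|\Lambda|\ge\delta$ implies $\|f_m\|_{U^s}\ge\delta^C$.
\end{lem}

\begin{proof}
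Consider finite families $\mc R\ni0$ of polynomials in $t$ whose coefficients are polynomials in auxiliary variables $h=(h_1,\dots,h_n)$. Degrees and leading terms refer to $t$. We require that differences of distinct members have positive degree, and we mark a member $R_*$ of maximal degree. Call $\mc R$ \emph{good} if $|\Lambda|\ge\delta$ implies
\begin{equation}\label{good}
\int_{[-1,1]^n}\Big|\int_{I_h}\int_\T\prod_{R\in\mc R}g_{R,h}(x+R(t,h))\,dx\,dt\Big|\,dh\ge\delta^C
\end{equation}
for some intervals $I_h\subset[0,1]$ and $1$-bounded $g_{R,h}$ with $g_{R_*,h}=f_m$. If $i$ maximises $\deg(P_m-P_i)$, then $\{P_j-P_i\}_{0\le j\le k}$ is good, with $n=0$ and $R_*=P_m-P_i$.

Let $\mc R$ be good with $\deg R_*\ge2$. Apply Cauchy--Schwarz in $x$ to remove $g_{0,h}$. This introduces a variable $h'\in[-1,1]$, replaces $I_h$ by $I_h\cap(I_h-h')$, and replaces each remaining factor by $g_{R,h}(x+R(t+h'))\overline{g_{R,h}(x+R(t))}$. When $R$ is linear we regard this product as one function of $x+R(t)$. Let $Q$ be a non-zero member of least degree, chosen if possible with a leading term different from that of $R_*$. Translating $x$ by $Q(t)$ leads to the family
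\[
\{R(t)-Q(t):R\ne0\}\cup\{R(t+h')-Q(t):\deg R\ge2\},
\]
in which we mark $R_*(t+h')-Q(t)$. Differences still have positive degree. The marked member has degree $\deg R_*$, unless all non-zero members of $\mc R$ have the same leading term. In that case it has degree $\deg R_*-1$, and no member has larger degree. So the new family is good.

Let $w_d$ count the distinct leading terms of degree $d$. Our step keeps $w_d$ for $d>\deg Q$ and lowers $w_{\deg Q}$ by one. Thus $(\dots,w_2,w_1)$ decreases lexicographically, and after finitely many steps we reach a good family with $\deg R_*=1$.

The slopes $c_1(h),\dots,c_l(h)$ of the differences $R_*-R$, $R\ne R_*$, are non-zero polynomials. By the sublevel set estimate for polynomials, we can fix $h$ so that all $|c_i|\ge\delta^C$ and the integrand in \eqref{good} is at least $\delta^C$. Removing the $l$ unmarked functions one at a time by the same Cauchy--Schwarz step gives
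\[
\int_{[-1,1]^l}\Big|\int_\T\Delta_{c_1y_1}\cdots\Delta_{c_ly_l}f_m\,dx\Big|\,dy\ge\delta^C .
\]
Cauchy--Schwarz and a change of variables now yield $\|f_m\|_{U^{l+1}}\ge\delta^C$.
\end{proof}

For $0\le m\le k$ and $\xi=(\xi_{m+1},\dots,\xi_k)\in\Z^{k-m}$, put
\[
\Lambda_m(f_0,\dots,f_m;\xi)=\int_I\int_\T\prod_{j\le m}f_j(x+P_j(t))\,e\Big(\sum_{j>m}\xi_jP_j(t)\Big)\,dx\,dt .
\]
We prove the following statement about $1$-bounded functions by induction on $m$.
\begin{itemize}
\item[$(H_m)$] If $|\Lambda_m|\ge\delta$, then $|\xi|\le\delta^{-C}$, and $\hat f_0(\zeta)\ne0$ for some $|\zeta|\le\delta^{-C}$.
\end{itemize}
The statement $(H_k)$ gives Lemma \ref{single} for $j=0$. The other cases follow by translating $x$ by $P_j(t)$, since the polynomials $P_i-P_j$, $i\ne j$, are again linearly independent. The statement $(H_0)$ follows from van der Corput's lemma and linear independence.

Assume $(H_{m-1})$ and $|\Lambda_m|\ge\delta$. Put
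\[
G(y,t)=\prod_{j<m}f_j\big(y+P_j(t)-P_m(t)\big)\,e\Big(\sum_{j>m}\xi_jP_j(t)\Big),\qquad F(y)=\int_IG(y,t)\,dt .
\]
For $\zeta\in\Z$ we have
\begin{equation}\label{dual}
\int_I\int_\T G(y,t)e(\zeta y)\,dy\,dt=\Lambda_{m-1}\big(e(\zeta\,\cdot)f_0,f_1,\dots,f_{m-1};\zeta,\xi\big).
\end{equation}
Since $\Lambda_m=\int Ff_m$, we have $\Lambda_m(f_0,\dots,f_{m-1},\overline F;\xi)=\|F\|_2^2\ge\delta^2$. This is an instance of $\Lambda$, because $e(\xi_jP_j(t))=e(\xi_j(x+P_j(t)))e(-\xi_jx)$. So Lemma \ref{pet} gives $\|F\|_{U^s}\ge\delta^C$.

We show that for $n\ge1$ the bound $\|F\|_{U^{n+2}}\ge\delta^C$ implies $\|F\|_{U^{n+1}}\ge\delta^{C}$. There are a set $H\subset\T^n$ with $|H|\ge\delta^C$ and a measurable $\zeta:\T^n\to\Z$ such that
\[
\Big|\int\Delta_hF(y)e(\zeta(h)y)\,dy\Big|\ge\delta^C\qquad(h\in H).
\]
Integrate over $H$, replacing the absolute value by a unimodular factor, and expand $F(y+h_1+\dots+h_n)$ as an integral of $G$. Every other factor of $\Delta_hF(y)$ is independent of some $h_i$. Applying \eqref{box} for fixed $y$ and $t$, and then H\"older's inequality, gives
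\[
\int_H\int_H\Big|\int_I\int_\T\prod_\omega\mc C^{|\omega|}G\Big(y+\sum_ih_i^{\omega_i},t\Big)\,e(y\,\partial\zeta)\,dy\,dt\Big|\,dh^0dh^1\ge\delta^C,
\]
where $\partial\zeta=\sum_\omega(-1)^{|\omega|}\zeta(h^\omega)$. As in \eqref{dual}, the inner integral is an instance of $\Lambda_{m-1}$ with frequencies $(\partial\zeta,0,\dots,0)$. By $(H_{m-1})$, we have $|\partial\zeta|\le\delta^{-C}$ on a subset of $H^2$ of measure at least $\delta^C$.

Fixing $h^1$ and the value of the integer $\partial\zeta$, we find a subset of $H$ of measure at least $\delta^C$ on which $\zeta=\zeta_1+\dots+\zeta_n$. Here $\zeta_i$ is integer-valued and independent of $h_i$. Expanding the square and using \eqref{box} again,
\begin{align*}
\delta^C&\le\int_{\T^n}\Big|\int\Delta_hF(y)\,e\Big(y\sum_i\zeta_i(h)\Big)dy\Big|^2dh\\
&\le\iint\big\|F(y+\cdot)\overline{F(y'+\cdot)}\big\|_{U^n}\,dy\,dy'\le\|F\|_{U^{n+1}}^2 .
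\end{align*}
After $s-2$ such steps we have $\|F\|_{U^2}\ge\delta^C$. So \eqref{dual} has modulus at least $\delta^C$ for some $\zeta$, and one more application of $(H_{m-1})$ gives $(H_m)$.

\section{\bf Positivity of the counting integral: Proof of Theorem \ref{dense}}\label{s5}

Fix a dyadic number $\kappa\le1/(40k)$. After replacing $t$ by a small multiple of $t$, we may assume that
\begin{equation}\label{small}
|P_j(r\tau)|\le\kappa\rho_j/2\qquad(r\le1/2,\ 1\le\tau\le2).
\end{equation}
We will choose a large dyadic number $\lambda_0$, then a small $\eta>0$, then a large $K$. Implicit constants are independent of these three parameters and of $f$.

Let $d\mu=\alpha^{-1}f\,dx$. Let $I_m(x)$ be the dyadic interval of length $2^{-m}$ containing $x$, and put $D_m(x)=2^m\mu(I_m(x))$. Define
\[
G_m=\{x:\ D_m(x)\ge\eta,\ \ D_{m+l}(x)\le2^{\eta l}D_m(x)\text{ for all }l\ge0\}.
\]

\begin{lem}\label{scale}
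Let $K$ be large in terms of $\eta$, and let $N=\lceil K\log(1/\alpha)\rceil$. There is $n\in(N,2N]$ such that the set $G=\bigcap_{j=1}^kG_{d_jn}$ satisfies $\mu(G)\ge1-2k\eta$.
\end{lem}

\begin{proof}
We have $\mu\{D_m<\eta\}\le\eta$. Let $B_m$ be the set where $D_m\ge\eta$ but the second condition fails. Since $D_{m+l}\le1/\alpha$, it can fail there only for $l\le N$. Put $b_i=\log^+(D_{i+1}/D_i)$. For $x\in B_m$, the average of $b_i(x)$ over some block $m\le i<m+l$ exceeds $\eta\log2$. The maximal inequality on $\Z$ therefore gives
\[
\sum_{m\le2d_kN}1_{B_m}\lesssim\eta^{-1}\sum_{i<(2d_k+1)N}b_i\qquad\mu\text{-almost everywhere}.
\]
The entropies $H_i=\int D_i\log D_i\,dx$ increase and lie in $[0,\log(1/\alpha)]$. By the bound $D_{i+1}\le2D_i$ and Pinsker's inequality,
\[
\int b_i\,d\mu=\int b_iD_{i+1}\,dx\le2\|D_{i+1}-D_i\|_1\lesssim(H_{i+1}-H_i)^{1/2}.
\]
Cauchy--Schwarz in $i$ now gives $\sum_{m\le2d_kN}\mu(B_m)\lesssim\eta^{-1}K^{-1/2}N$. For large $K$, some $n\in(N,2N]$ thus has $\sum_j\mu(B_{d_jn})\le k\eta$.
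\end{proof}

The set $G$ may be very sparse at the scales between $\rho_j$ and $\rho_{j+1}$. To ignore those scales we use a limiting form of Proposition \ref{sob}.

\begin{lem}\label{tri}
Let $g_j:[0,1)^{j-1}\times\R\to\mathbb C$ be $1$-bounded, and let $\lambda\ge1$. Suppose that $g_i*\phi_{1/\lambda}=0$ for some $i$, the convolution being in the last variable. Then
\[
\int_{[0,1)^k}\Big|\int_1^2\prod_{j=1}^kg_j\big(u_1,\dots,u_{j-1},u_j+\gamma_j(\tau)\big)\,d\tau\Big|\,du\lesssim\lambda^{-\sigma}.
\]
\end{lem}

\begin{proof}
Fix a power of two $L\ge4(1+\max_j\sup_{[1,2]}|\gamma_j|)$. Redefine $g_j$ outside $[0,1)^{j-1}\times[-L/2,L/2)$ so that it is $L$-periodic in every variable. At the points that occur in the integral, we then have $g_i*\phi_{1/\lambda}=O(1/\lambda)$. So it suffices to prove the bound with $g_i-g_i*\phi_{1/\lambda}$ in place of $g_i$, for arbitrary $1$-bounded periodic functions. By approximation in $L^1$ we may assume that they are continuous.

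Let $r=2^{-m}$ with $m\to\infty$, and define functions on $\T$ by $f_j(x)=g_j(x/\rho_1,\dots,x/\rho_j)$. Uniformly in $x$ and $\tau$,
\[
f_j(x+P_j(r\tau))=g_j\big(x/\rho_1,\dots,x/\rho_{j-1},x/\rho_j+\gamma_j(\tau)\big)+o(1).
\]
The same relation holds between $S_\lambda f_i$ and $g_i*\phi_{1/\lambda}$. By Weyl's criterion, the distribution of $(x/\rho_1,\dots,x/\rho_k)$ tends to the uniform one on $(\R/L\Z)^k$. Apply Proposition \ref{sob} with $f_i-S_\lambda f_i$ in the $i$-th slot, and pass to the limit.
\end{proof}

Take $n$ and $G$ from Lemma \ref{scale}. Put $r=2^{-n}$, $n_j=d_jn$ and $T=T_{r,[1,2]}$. For large $K$ we have $\alpha^{C_0}\le r\le\alpha^{4/\sigma}$, with $C_0$ depending on $K$. Define
\[
f_j=\frac{1_Gf}{\alpha D_{n_j}},\qquad\text{so that}\quad0\le f_j\le\frac f{\alpha\eta}.
\]
By the definition of $G$,
\begin{equation}\label{frost}
\text{$f_j$ has average at most $2^{\eta l}$ on each dyadic interval of length $2^{-l}\rho_j$.}
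\end{equation}
Hence $\|S_\lambda f_j\|_\infty\lesssim\lambda^\eta$ for dyadic $\lambda\ge1$. We will find a set $X\subset G$ with
\begin{equation}\label{goal}
\int_XT(f_1,\dots,f_k)\,d\mu\ge1/8 .
\end{equation}
This proves the theorem with $c_0=\eta^k/8$. We expand the integrand by \eqref{tele}.

\emph{The main term.} Let $X$ be the set of $x\in G$ such that, for every $j$, the interval $I=I_{n_j}(x)$ satisfies
\[
\mu(I\cap G)\ge(1-\sqrt\eta)\mu(I),\qquad\operatorname{dist}(x,\partial I)\ge\kappa\rho_j .
\]
For each $j$, the first condition removes measure at most $2k\sqrt\eta$, by Markov's inequality. The second removes at most $2\kappa^{1-\eta}$, by the definition of $G$. So $\mu(X)\ge1/2$ for small $\eta$.

Let $x\in X$ and $y=x+P_j(r\tau)$. By \eqref{small}, $y$ lies in $I=I_{n_j}(x)$ at distance at least $\kappa\rho_j/2$ from its ends. By \eqref{frost} with $l=0$, the complement of $I$ contributes $O(1/\lambda_0)$ to $S_{\lambda_0}f_j(y)$. The average of $f_j$ on $I$ is at least $1-\sqrt\eta$. By \eqref{frost}, its averages on the dyadic subintervals of length $2^{-l}\rho_j$ therefore lie between
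\[
1-2^l(2^{\eta l}-1+\sqrt\eta)\quad\text{and}\quad2^{\eta l}.
\]
Take $l$ large in terms of $\lambda_0$, and then $\eta$ small. The contribution of $I$ is then
\[
\int_I\phi_{\rho_j/\lambda_0}(y-v)\,dv+O(1/\lambda_0)=1+O(1/\lambda_0).
\]
For large $\lambda_0$ we conclude that $\int_XT(S_{\lambda_0}f_1,\dots,S_{\lambda_0}f_k)\,d\mu\ge1/4$.

\emph{The remaining terms.} We claim that for every dyadic $\lambda\ge2$ and every $1$-bounded $\lambda$-localised tuple $g$,
\begin{equation}\label{rel}
\int_G|T(g)|\,d\mu\lesssim\lambda^{2k\eta-\sigma/2}.
\end{equation}
If $\eta\le\sigma/(12k)$, this bounds the contribution of the double sum in \eqref{tele} by $O(\sum_\lambda\lambda^{3k\eta-\sigma/2})=O(\lambda_0^{-\sigma/4})$. That gives \eqref{goal} for large $\lambda_0$.

If $\lambda^2\ge1/r$, then $\alpha^{-1}\le\lambda^{\sigma/2}$, and \eqref{rel} follows from Proposition \ref{sob} and $d\mu\le\alpha^{-1}dx$.

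Now let $\lambda^2=2^l$ with $l<n$. Let $y_j=y_j(x)$ be the left endpoint of $I_{n_j}(x)$, and let $y_j+\rho_ju_j$ be that of $I_{n_j+l}(x)$. Thus $u_j=u_j(x)$ lies in $\mc U=2^{-l}\Z\cap[0,1)$. By Bernstein's inequality, $|T(g)(x)|=\Phi+O(1/\lambda)$, where
\[
\Phi(y_1,u_1,\dots,y_k,u_k)=\Big|\int_1^2\prod_jg_j\big(y_j+\rho_j(u_j+\gamma_j(\tau))\big)\,d\tau\Big|.
\]
Let $G_j'=\{D_{n_j+l}\le\lambda^{2\eta}D_{n_j}\}$, which contains $G$. Given $I_{n_j}(x)$, the conditional $\mu$-probability that $x\in G_j'$ and $u_j(x)=u$ is at most $\lambda^{2\eta}/|\mc U|$ for each $u\in\mc U$. Since $l<n$, the interval $I_{n_j}(x)$ determines $y_1,u_1,\dots,u_{j-1},y_j$ and membership of $G_1',\dots,G_{j-1}'$. Conditioning for $j=k,k-1,\dots,1$ in turn gives
\[
\int_G\Phi\,d\mu\le\lambda^{2k\eta}\ \max_{y_1}\,\E_{u_1\in\mc U}\ \max_{y_2}\,\E_{u_2\in\mc U}\cdots\max_{y_k}\,\E_{u_k\in\mc U}\ \Phi,
\]
where $y_j$ ranges over $\rho_j\Z\cap[0,1)$. Choose maximisers $y_j=Y_j(u_1,\dots,u_{j-1})$, and extend them to $[0,1)^{j-1}$ to be constant on the cells of the grid. Up to an error $O(1/\lambda)$, the iterated expression is the integral in Lemma \ref{tri} for the functions
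\[
(u_1,\dots,u_{j-1},v)\mapsto g_j\big(Y_j(u_1,\dots,u_{j-1})+\rho_jv\big).
\]
That lemma applies with $\lambda/2$ in place of $\lambda$, so the expression is $O(\lambda^{-\sigma})$. This proves \eqref{rel} and Theorem \ref{dense}.

\section{\bf Existence of polynomial patterns: Proof of Theorem \ref{main}}\label{s6}

Take $\epsilon=\sigma_0/(8(C_0+k+1))$, with $\sigma_0$ from Lemma \ref{single} and $C_0$ from Theorem \ref{dense}. By Frostman's lemma, $E$ contains a compact set $E'$ of diameter at most $1/4$ that carries a probability measure $\mu$ with $\mu(I)\lesssim_\mu|I|^{1-\epsilon}$ for all intervals $I$. Regard $\mu$ as a measure on $\T$. Let $\psi$ be a smooth probability density supported in $[-1,1]$, and put $\mu_\lambda=\mu*\psi_{1/\lambda}$. Then $0\le\mu_\lambda\le A\lambda^\epsilon$ for all $\lambda\ge1$, for some $A=A(\mu)\ge2$.

Let $L$ be large. Apply Theorem \ref{dense} to $f=\alpha\mu_L$, where $\alpha=(AL^\epsilon)^{-1}$. We obtain $r\in[\alpha^{C_0},\alpha]$ such that
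\[
\Lambda(\mu_L)\ge c_0,\qquad\text{where}\quad\Lambda(g)=\frac1r\int_r^{2r}\int_\T\prod_{j=0}^kg(x+P_j(t))\,dx\,dt .
\]
The Fourier coefficients of $\mu_{2\lambda}-\mu_\lambda$ are $O(|\xi|/\lambda)$. So the part of its Fourier series with $|\xi|<\lambda^{1/4}$ is $O(\lambda^{-1/2})$ uniformly. The remaining part is $O(A\lambda^\epsilon)$, and Lemma \ref{single} applies to it. Replacing one function at a time gives
\[
|\Lambda(\mu_{2\lambda})-\Lambda(\mu_\lambda)|\lesssim_A r^{-1}\lambda^{(k+1)\epsilon-\sigma_0/4}\lesssim_A\lambda^{-\sigma_0/8}\qquad(\lambda\ge L).
\]
If $L$ is large enough, it follows that $\Lambda(\mu_\lambda)\ge c_0/2$ for all $\lambda=2^iL$, $i\ge0$.

For each such $\lambda$ there are therefore $x\in[0,1]$ and $t\in[r,2r]$ with all the points $x+P_j(t)$, $0\le j\le k$, within $1/\lambda$ of $E'+\Z$. By compactness, there are $x$ and $t\in[r,2r]$ with all these points in $E'+\Z$. Finally, $r\le\alpha\to0$ as $L\to\infty$. For large $L$ the points are thus distinct and lie in a single translate of $E'$. This proves Theorem \ref{main}.

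\section{\bf Salem sets without patterns: Proof of Theorem \ref{dich}}\label{s7}

In case (i), two of the three orders are equal and the third is larger. Take as base point one of the two points whose difference has the larger order. The other two points then give a relatively curved pair, and Theorem \ref{main} applies.

In case (ii), let $d$ be the common order. The coefficients of $t^d$ in $0,P_1,P_2$ are distinct. Hence there are $\beta\in(0,1)$ and $t_0,A>0$ such that, for $0<|t|\le t_0$, the points of the pattern can be labelled $x,x',x''$ with
\begin{equation}\label{approx}
x\ne x',\qquad|(1-\beta)x+\beta x'-x''|\le A|x-x'|^{1+1/d}.
\end{equation}
We avoid \eqref{approx} by combining Shmerkin's random construction \cite{Shm} with a version of Behrend's sets \cite{Beh} that works for every real ratio $\beta$. Say that $Z\subset\R$ is \emph{$\Delta$-free} if $|(1-\beta)a+\beta b-c|>\Delta$ whenever $a,b,c\in Z$ are not all equal.

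\begin{lem}\label{digits}
For every $\eta>0$ there are $N\ge2$ and $D\subset\{0,\dots,N-1\}$ with $|D|\ge N^{1-\eta}$ such that every cyclic shift of $D$ modulo $N$ is $2$-free.
\end{lem}

\begin{proof}
Fix a large even $m$. Implicit constants in this proof may depend on $m$ and $\beta$. We will find arbitrarily large $Y$ and $3$-free sets $Z\subset[0,Y]$ with $|Z|\gtrsim Y^{1-35/m}$.

This suffices. Rounding $Z$ down gives a $2$-free set $D$ of integers of the same size. Let $N=\lceil10Y/\min(\beta,1-\beta)\rceil$. A cyclic shift of $D$ is either a translate of $D$, or consists of translates of two parts of $D$ lying within $Y$ of $0$ and of $N$ respectively. If $a$ and $b$ are in different parts, then $(1-\beta)a+\beta b$ is at distance at least $8Y$ from both parts. If they are in the same part, then any $c$ within $2$ of $(1-\beta)a+\beta b$ is in that part too. So every shift is $2$-free.

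\emph{Algebraic $\beta$.} Let $\beta$ have degree $g$, let $L$ be large, and let $\Gamma$ be the set of sums $\sum_{j<g}n_j\beta^j$ with integers $0\le n_j<L$. On $\Gamma^m$ the function $\sum_iz_i^2$ takes $O(L^{4g})$ values. Let $\Sigma$ be a level set with $|\Sigma|\gtrsim L^{gm-4g}$. Put $\pi(z)=\sum_{i=0}^{m-1}(CL)^iz_i$, with $C$ a large integer.

If $z,z',z''\in\Sigma$ are not all equal, then $w=(1-\beta)z+\beta z'-z''$ is non-zero, by strict convexity. For a fixed integer $q\ge1$, each $qw_i$ has integer coordinates of size $O(L)$ in the basis $1,\dots,\beta^{g-1}$. If $C$ is large, then $q\pi(w)$ has integer coordinates of size $O(L^m)$ that are not all zero. Liouville's inequality gives $|\pi(w)|\gtrsim L^{-m(g-1)}$. Since $\pi(\Sigma)\subset[0,O(L^m)]$, a dilate of $\pi(\Sigma)$ is the required set, with $Y$ comparable to $L^{gm}$.

\emph{Transcendental $\beta$.} We use Behrend's construction on a torus, as in \cite{GW}. Davenport and Schmidt \cite{DS} proved that the uniform exponent of simultaneous rational approximation to $\beta,\dots,\beta^m$ is at most $1/\lfloor m/2\rfloor$. In particular, there are arbitrarily large $X$ such that
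\begin{equation}\label{ds}
\max_{1\le j\le m}\|q\beta^j\|>X^{-3/m}\qquad\text{for all integers }1\le q\le X .
\end{equation}
Put $\varepsilon=X^{-7/m}$. For $v=(v_0,\dots,v_m)$ let $p_v(s)=\sum_jv_js^{m-j}$, and
\[
Q_1(v)=\int_0^1(1-s)p_v(s)^2\,ds,\qquad Q_2(v)=\int_0^1s\,p_v(s)^2\,ds .
\]
By pigeonholing, there is $S\subset[0,1/10]^{m+1}$ of measure $\gtrsim\varepsilon^4$ on which $v_0,v_m\le\varepsilon$ and on which each of $Q_1,Q_2$ varies by at most $\varepsilon$. By averaging, there is $\omega\in\T^{m+1}$ such that
\[
Z_0=\{a\in\Z\cap[0,X]:\ (a\beta^j+\omega_j)_{0\le j\le m}\in S+\Z^{m+1}\}
\]
has $\gtrsim\varepsilon^4X$ elements.

Suppose that $a,b,c\in Z_0$ satisfy $|(1-\beta)a+\beta b-c|\le\varepsilon$, and let $v,v',v''$ be the corresponding points of $S$. Multiplying by $\beta^j$ gives $v''_j=v_j+v'_{j+1}-v_{j+1}+O(\varepsilon)$ for $j<m$. This holds modulo one, and hence in $\R$. The first and last coordinates are $O(\varepsilon)$, so $p_{v''}=(1-s)p_v+sp_{v'}+O(\varepsilon)$ on $[0,1]$. Therefore
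\[
\int_0^1s(1-s)(p_v-p_{v'})^2\,ds=Q_1(v)+Q_2(v')-Q_1(v'')-Q_2(v'')+O(\varepsilon)=O(\varepsilon).
\]
Thus $|v-v'|\lesssim\varepsilon^{1/2}$, that is, $\|(a-b)\beta^j\|\lesssim X^{-7/(2m)}$ for all $j\le m$. By \eqref{ds} we get $a=b$, and then $c=a$. So $Z=3\varepsilon^{-1}Z_0$ is $3$-free, and it has the required size with $Y=3X/\varepsilon$.
\end{proof}

Choose pairs $(N_m,D_m)$ from Lemma \ref{digits} with $\log|D_m|/\log N_m\to1$, and put $L_m=L_0/(N_1\cdots N_m)$. By repeating each pair many times and taking $L_0<\min(t_0,1/2)$ small, we arrange that
\[
L_{m+1}=L_m^{1+o(1)},\qquad AL_m^{1+1/d}\le L_{m+1}\quad(m\ge0).
\]
Let $E_0=[0,L_0]$. To form $E_{m+1}$, divide each interval of $E_m$ into $N_{m+1}$ equal closed parts, and keep the parts indexed by a uniformly random cyclic shift of $D_{m+1}$. All shifts are chosen independently. A $2$-free set contains no two consecutive integers, so the intervals of $E_m$ are disjoint. Let $E=\bigcap_mE_m$.

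Suppose that $x,x',x''\in E$ satisfy \eqref{approx} and lie in one interval of $E_m$. Their next digits $a,b,c$ satisfy $|(1-\beta)a+\beta b-c|\le2$, so they are equal. By induction $x=x'$, a contradiction. Thus $E$ avoids the pattern for $0<|t|\le t_0$. If $P_1(t)=t$, larger values of $|t|$ are excluded because $L_0<t_0$.

It remains to estimate the Fourier dimension. The set $E_m$ consists of $K_m=L_m^{-1+o(1)}$ intervals. Let $\mu_m$ be normalised Lebesgue measure on $E_m$, and let $\mu$ be the weak limit. Given $E_m$, the difference $\hat\mu_{m+1}(\xi)-\hat\mu_m(\xi)$ is a sum of $K_m$ independent variables of mean zero, each bounded by $2K_m^{-1}\min(1,|\xi L_{m+1}|^{-1})$. By Hoeffding's inequality and a union bound, with positive probability
\[
|\hat\mu_{m+1}(\xi)-\hat\mu_m(\xi)|\lesssim K_m^{-1/2}\min\big(1,|\xi L_{m+1}|^{-1}\big)\big(m+\log(2|\xi|)\big)^{1/2}
\]
for all $m$ and all integers $\xi\ne0$. For any small $\eta>0$, the right side is at most a constant times $|\xi|^\eta L_m^{1/2-\eta}\min(1,|\xi L_m|^{-1})$. Summing in $m$ gives $|\hat\mu(\xi)|\lesssim_\eta|\xi|^{-1/2+2\eta}$. The bound extends to real $\xi$, because $\mu$ is its own periodisation multiplied by a smooth cutoff. Hence $E$ has Fourier dimension one, and so also Hausdorff dimension one.

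\section{\bf A lower bound for the threshold: Proof of Theorem \ref{two3}}\label{s8}

We need large sets whose squared differences stay away from the integers. They come from the trace argument familiar from Pisot numbers.

\begin{lem}\label{trace}
Let $\eta>0$. For all large $X$ there is a $1$-separated set $D\subset[0,X]$ with $|D|\gtrsim_\eta X$ such that $\|(a-b)^2\|\ge X^{-\eta/2}$ for all distinct $a,b\in D$.
\end{lem}

\begin{proof}
Let $F\subset\R$ be a totally real number field of degree $g+1$ with $g\ge4/\eta$. Let $\iota_1,\dots,\iota_g$ be its other embeddings. The integers of $F$ form a lattice in $\R^{g+1}$, so $\gtrsim_FX$ of them lie in $[0,X]$ and have all their other conjugates $O_F(1)$. By pigeonholing, there is a subset $D$ with $|D|\gtrsim_FX$ such that $|\iota_i(z)|\le1/(2g)$ for all $z\in D-D$ and all $i$.

Let $z\in D-D$ be non-zero. Its norm is a non-zero integer, so $|z|\ge1$ and $\max_i|\iota_i(z)|\ge X^{-1/g}$. The trace $z^2+\sum_i\iota_i(z)^2$ is an integer, and $\sum_i\iota_i(z)^2\le1/4$. Hence $\|z^2\|=\sum_i\iota_i(z)^2\ge X^{-2/g}$.
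\end{proof}

Fix a small $\eta>0$ and a large integer $n\equiv2\pmod3$, and put $\kappa=2^{1/n}$. Let $\ell_0$ be very small in terms of $\eta$ and $n$. For $p\ge0$ define
\[
\ell_p=\ell_0^{\kappa^p},\qquad R_p=\ell_p/\ell_{p+1}.
\]
Then $\ell_{p+n}=\ell_p^2$, and the numbers $R_p$ are large and increasing. Choose digit sets $D_p\subset[0,R_p^{1-\eta}]$ as follows.
\begin{itemize}
\item If $p\equiv0\pmod3$, take the set from Lemma \ref{trace} with $X=R_p^{1-\eta}$.
\item If $p\equiv1\pmod3$, take $D_p=\{0\}$.
\item If $p\equiv2\pmod3$, take all the integers in $[0,R_p^{1-\eta}]$.
\end{itemize}
Let $E=\{\sum_{p\ge0}e_p\ell_{p+1}:e_p\in D_p\}$. This is a compact subset of $[0,1]$.

The terms with index at least $p$ sum to at most $2\ell_pR_p^{-\eta}$. So if two digit sequences first differ at $p$, the difference of the corresponding points is
\begin{equation}\label{diff}
\ell_{p+1}(z+\vartheta),\qquad z\in(D_p-D_p)\setminus\{0\},\qquad|\vartheta|\le2R_{p+1}^{-\eta}.
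\end{equation}
Its modulus lies in $[0.9\,\ell_{p+1},\ell_p/10]$, and necessarily $p\not\equiv1\pmod3$.

Suppose that $t\ne0$ and $t^2$ both lie in $E-E$. Write them as in \eqref{diff}, with data $(p,z,\vartheta)$ and $(q,z',\vartheta')$. The intervals $[\ell_{i+1}/2,\ell_i/10]$ are pairwise disjoint, and $t^2$ lies in those with $i=p+n$ and $i=q$. Hence $q=p+n$. Neither $p$ nor $q$ is $1$ modulo $3$, which forces $p\equiv0$ and $q\equiv2$. In particular $z'$ is an integer.

Since $D_{p+1}=\{0\}$, we have the better bound $|\vartheta|\le1/R_{p+1}\le1/R_p$. Since $\ell_{q+1}=\ell_{p+1}^2$, we have $(z+\vartheta)^2=z'+\vartheta'$. Therefore
\[
\|z^2\|\le|2z\vartheta+\vartheta^2|+|\vartheta'|\le5R_p^{-\eta}.
\]
This contradicts the bound $\|z^2\|\ge R_p^{-\eta/2}$ from Lemma \ref{trace}.

Finally, let $\mu$ be the measure on $E$ given by independent uniform digits, and put $K_p=\prod_{i<p}|D_i|$. By \eqref{diff}, an interval of length between $\ell_{p+1}$ and $\ell_p$ has measure at most $2/K_p$. We have $|D_i|\gtrsim_\eta R_i^{1-\eta}$ for $i\not\equiv1\pmod3$, and $\log R_{i+1}=\kappa\log R_i$. Grouping the indices in threes gives, for $p\ge1$,
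\[
\log K_p\ge\tfrac23(1-\eta)\kappa^{-5}\log(1/\ell_{p+1})-O_{\eta,\ell_0}(p).
\]
The mass distribution principle yields $\dim_{\mc H}(E)\ge\frac23(1-\eta)2^{-5/n}$. This exceeds $s$ if $\eta$ is small and $n$ is large, which proves Theorem \ref{two3}.

\end{document}
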